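\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathsf A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}

\title{Resistance and random walk in critical 3D percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the incipient infinite cluster of critical bond percolation on $\Z^3$, effective resistance is shown to be smaller than chemical distance by a power. It follows that the two Alexander--Orbach exponents, spectral dimension $4/3$ and chemical walk dimension $3$, cannot both be correct in three dimensions.

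We also prove that chemical distances, resistances, exit times and return probabilities are tight around deterministic scales. These scales satisfy the Einstein relation up to constants, and the rescaled random walk has nondegenerate subsequential limits. The proofs build on the recent quasi-multiplicativity theorem of Guo, Li and Zeng and on a path comparison inequality of Feng.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider bond percolation on $\Z^3$ at its critical parameter. Write $\La_n=[-n,n]^3\cap\Z^3$ and $\pi(n)=\Pr[0\lr\partial\La_n]$. By the \emph{incipient infinite cluster} (IIC) we mean the cluster $G$ of the origin under any subsequential weak limit of $\Pr[\,\cdot\mid 0\lr\partial\La_n]$. Let $\dist_G$ be its graph metric, or \emph{chemical distance}, and let $R_G$ be its effective resistance. Let $\{X_t\}$ be simple random walk on $G$ from $0$, with transition probabilities $p_t$.

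The spectral dimension $d_s$ and chemical walk dimension $d_w$ are defined, when they exist, by the following asymptotics in probability:
\[
p_{2t}(0,0)=t^{-d_s/2+o(1)},\qquad \mathcal M_t:=\max_{k\le t}\dist_G(0,X_k)=t^{1/d_w+o(1)}.
\]

\paragraph{The Alexander--Orbach exponents.}
Alexander and Orbach \cite{AO} conjectured that $d_s=4/3$ in every dimension. Kozma and Nachmias \cite{KN09}, using a criterion from \cite{BJKS}, proved that $d_s=4/3$ and $d_w=3$ in high dimensions. There the IIC behaves like a critical tree, and resistance grows linearly in chemical distance.

This picture is expected to fail below six dimensions. J\'arai and Nachmias \cite{JN} proved that resistance is sublinear for a simpler model, the trace of an oriented critical branching random walk in at most five spatial dimensions. For percolation on $\Z^3$, simulations suggest $R_G\approx\dist_G^{0.93}$.

In the plane, Kesten \cite{Kes86} proved that the walk is subdiffusive in the Euclidean metric. Ganguly and Lee \cite{GL} proved this in the chemical metric, and pointed to intermediate dimensions as the next case. More recently, \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} obtained the scaling limits of the metric and the walk on the triangular lattice, using conformal loop ensembles.

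\paragraph{Three dimensions.}
Critical percolation on $\Z^3$ has only lately become accessible. Absence of an infinite cluster was proved in 2026 through a reduction of Kozma and Nitzan \cite{KN24}. Feng \cite{Feng} then showed that $\pi(n)$ decays polynomially, and Guo, Li and Zeng \cite{GLZ} established quasi-multiplicativity and hyperscaling. These results describe which points are connected and how large the clusters are. The random walk also depends on the lengths and resistances of the connections, which are our subject.

\begin{theorem}\label{thm:gap}
There is $\e>0$ such that, almost surely, the IIC of $\Z^3$ satisfies
\[
R_G(0,x)\le \dist_G(0,x)^{1-\e}\quad\text{for all but finitely many }x\in V(G).
\]
Moreover, $t\,p_{2t}(0,0)\le \mathcal M_t^{1-\e}$ with probability tending to one. In particular, if $d_s$ and $d_w$ exist, then
\[
d_w\,(1-d_s/2)\le 1-\e,\qquad\text{so that}\qquad (d_s,d_w)\ne(4/3,3).
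\]
\end{theorem}

In high dimensions, $t\,p_{2t}(0,0)$ and $\mathcal M_t$ are both of order $t^{1/3}$. Note that the theorem excludes the pair of values. It does not exclude $d_s=4/3$ on its own, and we do not prove that the exponents exist.

The second theorem identifies the scales of the walk up to constants. Call a family of random variables \emph{tight in $(0,\infty)$} if their logarithms are tight. Let $\tau_n$ be the hitting time of $\partial\La_n$.

\begin{theorem}\label{thm:walk}
There are $c>0$ and deterministic functions $L,\rho$ such that, for $1\le r\le n$,
\[
(n/r)^c\lesssim \frac{L(n)}{L(r)},\ \frac{\rho(n)}{\rho(r)}\lesssim (n/r)^6,\qquad \rho(n)\lesssim n^{-c}L(n),
\]
and the following hold with $V(n):=n^3\pi(n)$ and $T(n):=\lceil\rho(n)V(n)\rceil$.
\begin{enumerate}
\item Under the joint law of $G$ and the walk, each of
\[
\frac{\dist_G(0,\partial\La_n)}{L(n)},\quad \frac{R_G(0,\partial\La_n)}{\rho(n)},\quad \frac{\tau_n}{T(n)},\quad \frac{\mathcal M_{T(n)}}{L(n)},\quad V(n)\,p_{2T(n)}(0,0)
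\]
is tight in $(0,\infty)$.
\item The processes $(n^{-1}X_{\lfloor tT(n)\rfloor})_{t\ge0}$ are tight. Every subsequential limit is almost surely continuous and unbounded.
\end{enumerate}
\end{theorem}

\paragraph{Handles.}
The main difficulty is that the length of a connection, given that one exists, is not monotone in the configuration. We start from a normalization that makes upper bounds automatic. It implies that, with positive probability, \emph{some} piece of some cluster is as long, or as resistive, as the upper bound allows.

We then show that such pieces can be cut out and wired into an arbitrary circuit at constant cost. Planar arm separation \cite{Kes87} is replaced by the following observation. As a shell is thickened, its crossing clusters can merge only a bounded number of times. At a thickness where merging is unlikely, Feng's inequality forces the clusters to emerge at well-separated places.

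The circuit we use has two parallel branches, each attached by exactly two edges. We call such a branch a \emph{handle}. A counting argument, in the tradition of Kesten's pattern theorem \cite{Kes63} and of Aizenman and Grimmett \cite{AG}, shows that with high probability \emph{every} crossing of an annulus passes through a macroscopic handle. This gives matching lower bounds. Since a current divides between the two branches while a path cannot, it also gives a gain in resistance at each scale.

\subsection{Preliminaries}

Distances and diameters in $\Z^3$ refer to the sup norm $|\cdot|$. We write $\La_r(z)=z+\La_r$ and $\pi(r,n)=\Pr[\La_r\lr\partial\La_n]$, and we omit integer parts. A configuration $\omega$ is identified with its graph of open edges. A \emph{path} is a lattice path, not necessarily open. The notation $A\lesssim B$ means $A\le CB$, and $\asymp$ means that both inequalities hold.

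Besides the Harris and BK inequalities, we use the fact that $\pi(n)\to0$ \cite[Thm.~1]{Feng}, the classical bound $\pi(r,n)\gtrsim r/n$ (see \cite[Prop.~1.2]{GLZ2}), and two recent theorems.

\begin{theorem}[\cite{GLZ}]\label{thm:glz}
For critical bond percolation on $\Z^3$, there is $K_0$ such that, for $1\le r\le n$ and $x\neq0$,
\[
\pi(r,n)\asymp\pi(n)/\pi(r),\qquad \Pr[0\lr x\text{ in }\La_{K_0|x|}]\gtrsim\pi(|x|)^2 .
\]
\end{theorem}

The preprint \cite{GLZ} uses an annulus estimate from a companion paper that its authors list as in preparation. Our results inherit this dependence, through Theorem~\ref{thm:glz} only.

It follows that $\pi(2n)\asymp\pi(n)$, and that $r\pi(r)\lesssim n\pi(n)$ for $r\le n$. Considering two small boxes and an annulus around both gives, for $|x-x'|\lesssim n$,
\begin{equation}\label{eq:pair}
\Pr[x\lr\partial\La_n(x),\ x'\lr\partial\La_n(x')]\lesssim\pi(|x-x'|)\,\pi(n).
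\end{equation}

\begin{theorem}[{\cite[Thm.~2]{Feng}}]\label{thm:feng}
Consider independent bond percolation on a finite graph, with arbitrary edge probabilities in $[0,1]$. For vertex sets $O,A,T$ with $\Pr[O\lr A]>0$,
\[
\Pr[O\nlr T\mid O\lr A]\le\max_\gamma\Pr[\gamma\nlr T]^{1/3},
\]
where $\gamma$ ranges over deterministic paths from $O$ to $A$.
\end{theorem}

Feng states this for a single vertex $O$, and the general case follows by contraction. In particular,
\begin{equation}\label{eq:feng}
\Pr[O\lr T]\ge\tfrac13\,\Pr[O\lr A]\,\min_\gamma\Pr[\gamma\lr T].
\end{equation}
Both inequalities remain valid after conditioning on the states of any fixed set of edges.

\section{Rewiring critical clusters}

\subsection{Gluing and blocking}

This subsection derives box-crossing estimates from Theorems~\ref{thm:glz} and~\ref{thm:feng}. We claim no novelty for them, but we need them in a specific form.

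\begin{lemma}\label{lem:sum}
It holds that $\sum_{k\le n}\pi(k)\lesssim n\pi(n)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:glz}, it suffices to show that $\inf_rK\pi(r,Kr)\to\infty$ as $K\to\infty$. Indeed, $r\pi(r)$ then doubles whenever $r$ is multiplied by a suitable constant.

Suppose instead that $K\pi(r,Kr)$ is bounded along a sequence of pairs $(r,K)$ with $K\to\infty$, and put $n=Kr$. Then $\pi(s,t)\lesssim s/t$ for $r\le s\le t\le n$. So a cylinder with a large fixed aspect ratio, and length between $Cr$ and $20n$, is traversed by an open path with probability at most $1/2$. Disjoint cylinders are independent.

This is the hypothesis of the roughness theorem of Aizenman and Burchard \cite[Thm.~1.3]{AB}, with short-distance cutoff $Cr$. That theorem gives $c>0$ such that, with probability tending to one, every open path of diameter at least $n$ in $\La_{4n}$ meets at least $K^{1+c}$ cubes of a grid of mesh $r$.

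With probability bounded below, there is an open crossing from $\La_n$ to $\partial\La_{4n}$. Each cube on its middle part has two disjoint connections to distance of order $n$. The BK inequality gives $K^{1+c}\lesssim K^3\pi(r,n)^2\lesssim K$, a contradiction.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
There are $c,C_0>0$ such that the following hold for all deterministic paths $\gamma,\gamma'$ of diameter at least $h\ge1$.
\begin{enumerate}
\item If both meet $\La_{100h}(z)$, then $\Pr[\gamma\lr\gamma'\text{ in }\La_{C_0h}(z)]\ge c$.
\item If $|z_i-z_{i+1}|\le h$ for $0\le i<k$, and $\gamma,\gamma'$ meet $\La_h(z_0),\La_h(z_k)$ respectively, then they are connected in $\bigcup_i\La_{C_0h}(z_i)$ with probability at least $c^{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that $h$ is large. Pass to subpaths in $\La_{102h}(z)$, of diameter at least $h/10$ and at mutual distance at least $h/4$. On the first, choose $h/10$ points with $|x_i-x_j|\ge|i-j|$. Choose points $x_i'$ on the second in the same way.

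Let $N$ count the pairs $(i,j)$ with $x_i\lr x'_j$ in $\La_{C_0h}(z)$. Theorem~\ref{thm:glz} gives $\E N\gtrsim h^2\pi(h)^2$. The neighborhoods of the two subpaths are independent, so \eqref{eq:pair} and Lemma~\ref{lem:sum} give
\[
\E N^2\lesssim\Big(h\pi(h)\sum_{k\le h}\pi(k)\Big)^2\lesssim h^4\pi(h)^4 .
\]
This proves (1).

For (2), trim $\gamma$ so that it lies in $\La_{3h}(z_0)$. Let $j$ be the first index with $|z_j-z_0|\ge10h$; if there is none, use (1). Apply \eqref{eq:feng} with $O=\gamma$, $A=\La_h(z_j)$ and $T=\gamma'$, and conclude by (1) and induction on $k$.
\end{proof}

\begin{lemma}[Blocking]\label{lem:block}
There is $K$ with $\sup_r\pi(r,Kr)<1$.
\end{lemma}

\begin{proof}
We use a renormalization in the style of \cite{KN24,Feng}. If the lemma fails, there are $r$ and $t$ with $t/r\to\infty$ and $\pi(r,t)\to1$.

Let $T$ be one of the $24$ quarter-faces of $\La_t(y)$, and let $\gamma$ be a path from $y$ stopped at $\partial\La_{t/2}(y)$. By symmetry and the Harris inequality, $T\lr\La_r(y)$ in $\La_t(y)$ with probability $1-o(1)$. Any path from $T$ to $\La_r(y)$ is connected to $\gamma$ with probability $1-o(1)$, by Lemma~\ref{lem:glue}(2) applied in order $\log(t/r)$ disjoint annuli. Theorem~\ref{thm:feng} now gives $\Pr[\gamma\lr T\text{ in }\La_t(y)]=1-o(1)$.

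A path from $\gamma$ to $T$, read backward, begins with another path of the same kind. So Theorem~\ref{thm:feng} allows this step to be iterated a bounded number of times. Partition the edges of a slab into cubical cells $Q_x$ of side $20t$, indexed by $x\in\Z^2$, and let $A_x$ be the central cube of radius $t$ in $Q_x$. Take twenty steps toward a neighboring cell $Q_{x'}$, always choosing a quarter-face that points back toward the axis. We find that any path from outside $Q_x$ to $A_x$ is connected to $A_{x'}$, within $Q_x\cup Q_{x'}$, with probability at least $1-\eta^6$, where $\eta=o(1)$.

Condition $Q_0$ to be fully open. Reveal further cells one at a time, each adjacent to a successful cell. Call $x$ \emph{successful} if, when $Q_x$ is revealed, two conditions hold:
\begin{itemize}
\item $0\lr A_x$ in the revealed cells;
\item for every unrevealed neighbor $x'$, the conditional probability that $0\lr A_{x'}$ in the revealed cells together with $Q_{x'}$ is at least $1-\eta$.
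\end{itemize}
The cell $0$ is successful. For a later cell, the first condition fails with conditional probability at most $\eta$. Theorem~\ref{thm:feng} bounds the conditional probability of $\{0\lr A_x,\ 0\nlr A_{x'}\}$ by $\eta^2$. By Markov's inequality, the cell succeeds with conditional probability at least $1-5\eta$.

For small $\eta$, the exploration dominates supercritical site percolation on $\Z^2$. This contradicts $\pi(n)\to0$.
\end{proof}

We record three standard consequences. They follow from independence, the Harris inequality and the BK inequality, respectively.
\begin{itemize}
\item[(B1)] There is $\sigma\in(0,1)$ with $\pi(r,n)\lesssim(r/n)^\sigma$.
\item[(B2)] For $\delta>0$, with probability at least $c(\delta)>0$, the box $\La_r$ contains no open path of diameter at least $\delta r$.
\item[(B3)] The maximal number of edge-disjoint such paths has an exponential tail, uniformly in $r$.
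\end{itemize}

\subsection{Arms and ports}

A \emph{shell} is a set $S=\{x:\alpha r\le|x-z|\le\beta r\}$, with one of its two boundary spheres designated as the \emph{back}. The \emph{level} of a point of $S$ is its distance from the back, and $S_t$ denotes the set of points of level at most $t$. The edges \emph{behind level $t$} are those of $S_t$, together with all edges on the far side of the back.

Fix $t$. An \emph{arm} is a cluster of $\omega\cap S_t$ that meets both the back and level $t$. List the arms as $\A_1,\A_2,\dots$ in a fixed order. Given $h$, put $\ell=t+C_1h$, where $C_1=C_0+20$.

\begin{definition}[Ports]
A \emph{port system} $\varsigma$ consists of a set $I$ of arms and points $y_i$, $i\in I$, taken from a fixed $h$-net of level $\ell$, such that the cubes $\La_{10h}(y_i)$ are disjoint. Put $B_i=\La_{3h}(y_i)$ for $i\in I$, and $B_i=\emptyset$ otherwise. Let $E_\varsigma$ be the event that
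\begin{itemize}
\item[(P1)] for each $i\in I$, the arm $\A_i$ is connected to $\La_h(y_i)$ in $S_\ell$;
\item[(P2)] no open path in $S_{\ell+h}$ meets two of the sets $\A_i\cup B_i$.
\end{itemize}
\end{definition}

By (P2), an open excursion from the back that leaves $S_t$ but stays in $S_\ell$ begins and ends in the same arm. It can therefore be rerouted inside $S_t$. We use this without further comment.

\begin{lemma}[Separation]\label{lem:sep}
Given $\alpha<\beta$ and $\theta>0$, there are $M,\e>0$ with the following property. For large $r$ and $h=\e r$, there is a deterministic $t$, with $\ell+C_1h\le(\beta-\alpha)r$, such that with probability at least $1-\theta$ the shell is \emph{separated}. This means that it has at most $M$ arms, and that $E_\varsigma$ holds for a port system in which $I$ is the set of all arms connected to level $\ell$ in $S$.
\end{lemma}

\begin{proof}
The number $N_t$ of arms is nonincreasing in $t$. It drops between $t$ and $t'$ if two arms become connected in $S_{t'}$. By (B3), it has bounded expectation at the middle level. So there is $t$ beyond the middle such that two arms are connected in $S^+:=S_{t+2C_1h}$ with probability $O(\e)$.

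Condition on $\omega\cap S_t$, and write $\Pr'$ for the conditional law on $S^+$. Outside an event of probability $O(1/M+\sqrt\e)$, there are at most $M$ arms, and $\Pr'[\A_i\lr\A_j]\le\eta:=\sqrt\e$ for all $i\ne j$.

Write $\hat B(y)=\La_{10h}(y)$. Suppose that $T$ is an arm or a cube $\hat B(y')$. By Lemma~\ref{lem:glue}(1) and \eqref{eq:feng}, any path from an arm to $\La_h(y)$ is connected to $T$ with probability at least $c\,\Pr'[\hat B(y)\lr T]$. Another application of \eqref{eq:feng} gives, for $\lambda>0$,
\begin{equation}\label{eq:star}
\Pr'\big[\A_i\lr\La_h(y)\text{ for some net point $y$ with }\Pr'[\hat B(y)\lr T]\ge\lambda\big]\lesssim\lambda^{-1}\Pr'[\A_i\lr T].
\end{equation}

Let $\bar\A_i$ be the cluster of $\A_i$ in $S^+$. If it reaches level $\ell$, choose $y_i$ satisfying (P1), as a function of $\bar\A_i$. Fix such an $i$, and $j\ne i$. We discard three unlikely events.

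First, by \eqref{eq:star} with $T=\A_j$, outside an event of probability $O(\eta^{1/2})$ we have $\bar\A_i\neq\bar\A_j$ and $\Pr'[\hat B(y)\lr\A_j]<\eta^{1/2}$ at $y=y_i$.

Second, condition on such a cluster $\bar\A_i$. This can only make $\bar\A_j$ stochastically smaller. Hence $\bar\A_j$ meets $\hat B(y_i)$ with probability at most $\eta^{1/2}$. Now apply \eqref{eq:star} to $\A_j$ with $T=\hat B(y_i)$. Outside an event of probability $O(\eta^{1/4})$, the point $y_j$, if defined, satisfies $\Pr'[\hat B(y)\lr\hat B(y')]<\eta^{1/4}$ at $(y,y')=(y_i,y_j)$. In particular, these two cubes are disjoint.

Third, condition on both clusters. The two cubes are joined by an open path avoiding $\bar\A_i\cup\bar\A_j$ with probability at most $\eta^{1/4}$.

If none of these events occurs for any ordered pair $(i,j)$, then the shell is separated, apart from mergers of arms, which have probability at most $M^2\eta$. The total error is $O(1/M+M^2\e^{1/8})$. Choose $M$, and then $\e$.
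\end{proof}

Note that the number of port systems for at most $M$ arms is bounded independently of $r$.

\subsection{The rewiring lemma}

Fix $k$ and $c>0$. Consider the \emph{outer shell} $\{r\le|x|\le2r\}$, whose back is its outer sphere. Consider also at most $k$ \emph{inner shells}, whose backs are their inner spheres. We assume that the cubes they bound lie in $\La_{3r/4}$, at mutual distances at least $cr$. Let $\Omega$ be the region between the backs, including the shells themselves.

Each shell has its own parameters $t$ and $h\ge cr$. For each shell, fix a configuration $\xi$ behind level $t$, a port system $\varsigma$ with at most $k$ ports, and an event $\cE\subseteq E_\varsigma$ with $\Pr[\cE\mid\xi]\ge c$. Finally, divide some of the arms that have ports into \emph{groups}. All other arms are \emph{unused}.

\begin{lemma}[Rewiring]\label{lem:wire}
For large $r$, conditionally on all the configurations $\xi$, the following hold with probability at least $c'(k,c)>0$.
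\begin{enumerate}
\item Two distinct arms are connected in $\Omega$ if and only if they belong to the same group.
\item For each shell, the $\Omega$-clusters of its unused arms stay in the shell, and there is a configuration $\omega^*\in\cE$ extending $\xi$ in which all their edges are open.
\item Given two disjoint cubes in $\La_{3r/4}$, specified in advance, if one of them contains the $cr$-neighborhoods of all shells involved in a group, then its interior contains the $\Omega$-cluster of that group.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the ports of unused arms. For each group $g$, form a set $U_g$ by joining its cubes $B_i$ with tubes. There are boundedly many cubes, with sizes and gaps of order $r$, and we are in three dimensions. So for some $\delta=\delta(k,c)>0$ we can arrange the following:
\begin{itemize}
\item the tubes have width $\delta r$, and distinct sets $U_g$ are at distance at least $\delta r$;
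\item $U_g$ meets the sets $S_{\ell+h}$ only inside its cubes $B_i$;
\item in the situation of (3), the $\delta r$-neighborhood of $U_g$ lies in the specified cube.
\end{itemize}
We also take $\delta r<h$ for every shell.

An edge of $\Omega$ is a \emph{tube edge} if it lies in some $U_g$. Otherwise it is a \emph{body edge} if it lies in some $S_\ell$, and a \emph{wall edge} if not.

Reveal the body edges. Independently for each shell, with probability at least $c/2$ they leave $\cE$ with conditional probability at least $c/2$. Assume that this happens for every shell. We now impose independent conditions on the wall edges and the tube edges.

On the wall edges, require that there be no open path of diameter at least $\delta r/2$. Require also, for each shell, that the open wall edges in $S_{\ell+h}$ all be open in some $\omega^*\in\cE$ that agrees with $\xi$ and with the body edges of that shell. These events are decreasing. By (B2) and the Harris inequality, they hold together with probability bounded below.

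On the tube edges, require that any two arms of a group $g$ be connected using body edges and edges of $U_g$. By (P1) and (P2), a used arm $\A_i$ reaches $\La_h(y_i)$ through body edges and edges of $B_i$ with conditional probability at least $c/2$. Every path from $\A_i$ to $\La_h(y_i)$ contains a path of diameter at least $h$ in $\La_{2h}(y_i)$. Two such paths for the same group are connected in $U_g$ with probability bounded below, by Lemma~\ref{lem:glue}(2). Two applications of \eqref{eq:feng} therefore connect a given pair of arms with probability bounded below. The Harris inequality handles all pairs at once.

It remains to check that there are no other connections. An open path without tube edges that meets some $S_\ell$ stays in the corresponding $S_{\ell+h}$, because its wall segments are short. It is then open in $\omega^*$, so by (P2) it meets at most one set $\A_i\cup B_i$. An open path without tube edges that meets no $S_\ell$ is too short to join two sets $U_g$. Thus an open path in $\Omega$ can never pass from one group to another, or from an unused arm to any $U_g$ or any other arm. Claims (1)--(3) follow.
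\end{proof}

\section{Chemical distance and resistance}

We treat the two metrics together. Fix $p\in\{2,\infty\}$. Call a function $f$ \emph{admissible} on a graph $H$ if the vector of its edge increments has $\ell^p$ norm at most $1$. For vertex sets $A,B$, define
\[
m_H(A,B):=\sup\big\{\min_Bf-\max_Af: f\text{ admissible on }H\big\}.
\]
This is the graph distance when $p=\infty$, and the square root of the effective resistance when $p=2$. We omit the subscript when $H=\omega$.

Scales are now powers of two. Let $\mathcal A_r(z)$ be the set of open edges of $\La_r(z)$ that are connected to $\partial\La_{2r}(z)$. Define
\[
Z_r(z):=\sup_f\ \mathrm{Leb}\Big(\bigcup_{uv\in\mathcal A_r(z)}[f(u)\wedge f(v),\,f(u)\vee f(v)]\Big),\qquad a(r):=\|Z_r(0)\|_{2},
\]
where $f$ ranges over functions admissible on $\omega\cap\La_{3r}(z)$. The advantage of measuring a union is that repeated visits to a box cost nothing. The oscillation of an admissible function along an open path in a large cluster is at most the sum of $Z_r(z)$ over boxes covering the path. Similarly, for $r\le n/2$,
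\begin{equation}\label{eq:sub}
Z_n(0)\le\sum_{z\in r\Z^3\cap\La_n}Z_r(z),\qquad\text{so}\qquad a(n)\lesssim(n/r)^3a(r).
\end{equation}

\begin{theorem}\label{thm:tight}
For $p\in\{2,\infty\}$, and with $\sigma$ as in \textup{(B1)}, the following hold.
\begin{enumerate}
\item $a(n)\gtrsim(n/r)^{\sigma/4}a(r)$ for $r\le n$.
\item $\|Z_n(0)\|_q\le C_q\,a(n)$ for every $q<\infty$.
\item For every $\theta>0$ there is $\e>0$ such that, for all $n$, with probability at least $1-\theta$, we have $m(\La_n,\partial\La_{2n})\ge\e a(n)$, and every cluster of the annulus that crosses it has at least $\e V(n)$ vertices.
\end{enumerate}
\end{theorem}

\subsection{Regular scales}

Put $s=\sigma/16$ and $a^*(n)=\max_{r\le n}(n/r)^sa(r)$. Call $n$ \emph{regular} if $a^*(n)=a(n)$, and \emph{very regular} if $a(r)\le(r/n)^{2s}a(n)$ for all $r\le n$.

The summands in \eqref{eq:sub} split into boundedly many independent families. Rosenthal's inequality for nonnegative variables gives
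\[
\|Z_{Kr}(0)\|_q\le C_qK^3a(r)+C_qK^{3/q}\|Z_r(0)\|_q .
\]
For $q\ge12/s$, choose $K$ with $C_qK^{3/q}\le K^s/2$. Since $a^*(Kr)\ge K^sa^*(r)$, induction yields
\begin{equation}\label{eq:mom}
\|Z_r(0)\|_q\le C_q'\,a^*(r).
\end{equation}
At a regular scale $r$, the Paley--Zygmund inequality and a union bound for $q$th moments now give
\begin{equation}\label{eq:reg}
\Pr[Z_r(0)\ge a(r)/2]\gtrsim1,\qquad \E\max_{z\in\delta r\Z^3\cap\La_{3r}}Z_{\delta r}(z)\lesssim\delta^{s/2}a(r).
\end{equation}

We next extract the components of our circuit. A \emph{cell at scale $r$} is an inner shell of outer radius at most $r/1000$, with $h\ge cr$, together with a set of configurations $\xi$ behind level $t$ that has probability at least $c$. Each such $\xi$ comes with a port system $\varsigma$ of bounded size, an event $\cE\subseteq E_\varsigma$ with $\Pr[\cE\mid\xi]\ge c$, and one or two distinct arms in $I$, called \emph{terminals}.

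\begin{lemma}\label{lem:cells}
At every large regular scale $r$ there are cells of the following three kinds, with constants independent of $r$.
\begin{itemize}
\item A \emph{bottleneck} has two terminals. They are connected behind level $t$, and the removal of one edge outside the shell destroys this connection.
\item A \emph{reservoir} has one terminal, which is connected behind level $t$ to at least $cV(r)$ vertices.
\item A \emph{resistor} has two terminals, connected behind level $t$. For every $\omega^*\in\cE$, there is a function, admissible on the part of $\omega^*$ in and inside the shell, that equals $0$ on one terminal and $c\,a(r)$ on the other.
\end{itemize}
\end{lemma}

\begin{proof}
In each case we find a deterministic shell, and an event of probability bounded below on which the required arms exist provided that the shell is separated. We then apply Lemma~\ref{lem:sep} with $\theta$ less than half this probability. Averaging over the boundedly many port systems and choices of terminals gives the cell. Put $u=r/2000$.

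\emph{Bottleneck.} By Theorem~\ref{thm:glz} and (B1), we can fix a large $K$ with $\pi(2u,Ku/2)^2\le\pi(u,Ku)/2$. By the BK inequality and Menger's theorem, with probability bounded below, $\La_u\lr\partial\La_{Ku}$ and this connection has a pivotal edge $e$ between radii $2u$ and $Ku/2$. At constant cost, assume that $e\subset\La_{u/8}(z)$ for a fixed $z$. Use the shell around $z$ with radii $u/4$ and $u/2$. The two halves of a self-avoiding crossing through $e$ supply the terminals.

\emph{Reservoir.} By \eqref{eq:pair} and the second moment method, with probability bounded below at least $cV(u)$ vertices of $\La_u$ are connected to $\partial\La_{2u}$. In the shell with these radii, each such vertex is connected behind level $t$ to one of the boundedly many arms in $I$.

\emph{Resistor.} By \eqref{eq:reg} and (B3), with probability bounded below there are vertices $v,w$, in one cluster of $\omega\cap\La_{2r}$ of diameter at least $r$, such that $m_{\omega\cap\La_{3r}}(v,w)\ge c_1a(r)$. The constants below are chosen successively, so that all events we discard have much smaller probability than this one.

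Work on the cluster of $v$ in $\omega\cap\La_{3r}$. Among admissible functions with $f(v)=0$ and $f(w)=c_1a(r)$, let $f$ be the unique minimizer of the Dirichlet energy. Truncation increases no edge increment. So $f$ obeys the maximum and minimum principles on each cluster of a subcube that avoids $v$ and $w$.

Take an open path from $v$ to $w$ in $\La_{2r}$. By \eqref{eq:reg}, for small $\delta$ the boxes $\La_{\delta r}(z)$ with $z\in\delta r\Z^3$ within distance $10\delta r$ of $v$ or $w$ account for at most half the range of $f$ on this path. There are $O(\delta^{-3})$ other boxes, and (B3) bounds the number of crossing clusters around each. So for one of these other points $z$, a cluster $C$ of $\omega\cap\La_{2\delta r}(z)$ carries an oscillation of $f$ of at least $c_2a(r)$.

Next choose $\delta'$ so that the maximum in \eqref{eq:reg} at scale $\delta'r$ is at most $c_2a(r)/10$. Consider a large fixed number of disjoint thin shells around $z$, between radii $2\delta r$ and $3\delta r$. By (B3), one of them contains no open path of diameter $\delta'r/2$. On each cluster of this shell, $f$ oscillates by at most $c_2a(r)/10$. Fix $z$ and the shell at constant cost.

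Consider the cluster containing $C$ in the cube bounded by level $\ell$. By the maximum and minimum principles, it has two vertices at level $\ell$ whose $f$-values differ by at least $c_2a(r)$. Each is connected in $S_\ell$ to an arm. These two arms lie in $I$ and are connected behind level $t$. The ranges of $f$ on them are at distance at least $c_2a(r)/2$. Truncating and translating $f$ completes the proof.
\end{proof}

\subsection{Every crossing passes through a handle}

\begin{definition}[Handles]
An \emph{$r$-handle} consists of two open edges $e,e'$, a component $H$ of $\omega\setminus\{e,e'\}$, and a cube $Q$ of radius at most $r$, called the \emph{territory}, such that:
\begin{enumerate}
\item $H$ lies in the interior of $Q$ and contains exactly one endpoint of each of $e,e'$;
\item $e$ and $e'$ are at distance at least $c_0r$, and lie on a common open cycle in $Q$;
\item $|H|\ge c_0V(r)$, and the two endpoints in $H$ are at $m_H$-distance at least $c_0a(r)$.
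\end{enumerate}
We then say that $e$ is \emph{$r$-marked}. Here $c_0>0$ is a small constant, fixed by the next lemma. Being a handle depends only on the edges of $Q$.
\end{definition}

Fix $\theta_0>0$, to be specified below. Call the outer shell around $z$ at scale $r$ \emph{good} if it is separated, with a port system satisfying $\Pr[E_\varsigma\mid\xi]\ge c$. This depends only on the edges of the shell. The number of port systems is bounded, so Lemma~\ref{lem:sep} allows us to choose the constants so that the shell is good with probability at least $1-\theta_0$.

\begin{lemma}[Planting]\label{lem:plant}
Let $r$ be large and regular. Let $\xi,\varsigma$ come from a good outer shell around $z$, and color the arms in $I$ red and blue in any way. Given $\xi$, the following hold with probability bounded below.
\begin{enumerate}
\item In $\La_{2r}(z)$, the arms in $I$ are all connected, and an arm outside $I$ is connected to no other arm.
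\item For each of the cubes $Q_\pm=\La_{r/4}(z\pm(r/2,0,0))$, there are two $r$-marked edges with territory $Q_\pm$ whose removal disconnects the red arms from the blue arms in $\La_{2r}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We describe a circuit whose nodes are the groups of Lemma~\ref{lem:wire}. A \emph{branch} is a bottleneck, a resistor and a second bottleneck in series, with a reservoir attached at one of its two inner nodes. A \emph{unit} consists of two branches in parallel, preceded and followed by a bottleneck.

Place the ten cells of one unit well inside $Q_-$, at mutual distances of order $r$, and those of another unit inside $Q_+$. Join the two units in series. Put the red arms in the first node and the blue arms in the last. By Lemmas~\ref{lem:cells} and~\ref{lem:wire}, this circuit is realized with probability bounded below. This gives (1).

In any branch, the two bottleneck edges $e,e'$ cut off a component $H$ containing the terminals of the resistor and the reservoir. The other branch completes a cycle. By Lemma~\ref{lem:wire}(3), both $H$ and this cycle lie in the cube of the unit.

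To bound $m_H$ from below, take the function supplied by the resistor for the configuration $\omega^*$ of Lemma~\ref{lem:wire}(2). Use it behind level $t$ and on the clusters of the unused arms. Extend it to the rest of $H$ by its two terminal values. The extension is admissible, so $(e,e',H)$ is a handle. Removing the first bottleneck edge from both branches of a unit gives (2).
\end{proof}

\begin{theorem}\label{thm:pattern}
For every $\theta>0$ there is $\delta>0$ such that the following holds with probability at least $1-\theta$, for all large very regular $n$. There is a set of at most $1/\delta$ edges that meets every open path from $\La_n$ to $\partial\La_{2n}$. Each of these edges is $r$-marked for some $r\in[\delta n,n/1000]$, with territory in the interior of the annulus.
\end{theorem}

\begin{proof}
\emph{Regular scales are plentiful.} The function $r^{-s}a^*(r)$ increases only at regular scales, and by \eqref{eq:sub} it increases by at most a bounded factor each time. Since $n$ is very regular, it increases by a factor of at least $2^{sk}$ between $2^{-k}n$ and $n$. Thus $(2^{-k}n,n]$ contains at least $\kappa k$ regular scales whenever $2^k\le n$, for an absolute $\kappa>0$. Fix $\theta_0$ with $\theta_0^{\kappa/8}\le1/32$.

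\emph{Cuts.} By (B3) and Menger's theorem, there is $M$ such that, with probability at least $1-\theta/2$, some $M$ or fewer open edges between radii $4n/3$ and $5n/3$ meet every crossing. We replace these by marked edges, one at a time.

Put $k_M=10$, and choose $k_{M-1},\dots,k_0$ successively, each sufficiently large in terms of the previous one, $M$ and $\theta$. The $j$th \emph{window} is the set of regular scales in $(2^{-k_{j-1}}n,2^{-k_j}n]$. Thus later windows contain larger scales.

A \emph{$j$-cut} is a set $F=F^0\cup F^1$ of open edges that meets every crossing, where:
\begin{itemize}
\item $F^0$ consists of at most $M-j$ edges between radii $4n/3$ and $5n/3$;
\item $F^1$ consists of at most $2j$ edges, marked at scales in the first $j$ windows, with specified territories in the interior of the annulus.
\end{itemize}
Let $\cC_j$ be the event that a $j$-cut exists. It suffices to show that $\Pr[\cC_{j-1}\setminus\cC_j]\le\theta/(2M)$ for $1\le j\le M$. Write $k=k_{j-1}$.

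\emph{There are many places to plant.} For $r$ in the $j$th window and $z\in(r/4)\Z^3$, let $D(z,r)$ be the event that $\cC_{j-1}\setminus\cC_j$ occurs, the outer shell around $z$ at scale $r$ is good, and some $(j-1)$-cut $F$ has the following properties:
\begin{itemize}
\item an edge of $F^0$ lies in $\La_{r-1}(z)$;
\item every edge of $F$ lies in $\La_{r-1}(z)$ or outside $\La_{90r}(z)$.
\end{itemize}

Select at least $\kappa k/4$ scales from the window, with consecutive ratios at least $4$. For a vertex $x$, the shells at these scales around $z(x,r)=(r/4)\lfloor4x/r\rfloor$ are disjoint. As $x$ ranges over $\La_{2n}$, there are $O(8^k)$ such sequences of shells. So the probability that half the shells in some sequence fail to be good is $O(8^k2^k\theta_0^{\kappa k/8})=O(2^{-k})$.

On $\cC_{j-1}\setminus\cC_j$, take a $(j-1)$-cut $F$. The set $F^0$ is nonempty, so let $x$ be an endpoint of one of its edges. The second property above fails at only $O(M)$ scales. Hence, for large $k$,
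\begin{equation}\label{eq:forward}
\frac{\kappa k}{10}\Big(\Pr[\cC_{j-1}\setminus\cC_j]-O(2^{-k})\Big)\le\sum_{z,r}\Pr[D(z,r)].
\end{equation}

\emph{Planting.} Fix $(z,r)$. For each configuration $\xi$ behind level $t$ of the outer shell that extends to a member of $D(z,r)$, choose one extension $\omega_\xi$, along with its cut $F$ and its port system. Color a vertex red if it is connected to $\La_n$ in $\omega_\xi\setminus F$, and blue otherwise. Since $F$ avoids the shell, each arm has a single color.

Let $D'(z,r)$ be the event that such a $\xi$ occurs and the conclusion of Lemma~\ref{lem:plant} holds for this coloring. Then
\begin{equation}\label{eq:cost}
\Pr[D(z,r)]\lesssim\Pr[D'(z,r)].
\end{equation}
Every $\omega'\in D'(z,r)$ has two properties.

(a) It has two $j$-cuts $F_+$ and $F_-$. The cut $F_\pm$ consists of the edges of $F$ outside $\La_{90r}(z)$ and the two marked edges with territory $Q_\pm$. Indeed, after these edges are removed, neither the segments of a path outside $\La_{2r}(z)$ nor its excursions inside can change color. The older territories have radius at most $r$, so they avoid $\La_{80r}(z)$ and are unaffected.

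(b) Every $j$-cut of $\omega'$ has an edge or a territory that meets $\La_{2r}(z)$. To see this, note that by (P2), distinct arms connected in $\omega_\xi\cap\La_{2r}(z)$ both belong to $I$. So any two boundary vertices of this cube that are connected inside it in $\omega_\xi$ are also connected inside it in $\omega'$. A $j$-cut of $\omega'$ avoiding the cube would therefore be a $j$-cut of $\omega_\xi$, which has none.

\emph{The planting can be located.} We claim that a configuration lies in only $O(M)$ of the events $D'(z,r)$. Among the pairs $(z,r)$ for which it does, take one with $r$ minimal, and consider its cut $F_+$. By (b), every such pair $(z,r)$ has $z$ within distance $5r$ of one of the at most $2M$ edges of this cut.

Suppose that two pairs $(z,r)$ and $(z',r')$ are close to the same edge, and that $r'\le r/100$. Then $\La_{2r'}(z')$ lies in $\La_{6r}(z)$ and misses one of the cubes $Q_\pm$ of $(z,r)$. The corresponding cut from (a) contradicts (b) for $(z',r')$. So each edge accounts for boundedly many pairs, which proves the claim.

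Together with \eqref{eq:forward} and \eqref{eq:cost}, this gives $\Pr[\cC_{j-1}\setminus\cC_j]\lesssim M/k+2^{-k}$, which is small enough for large $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tight}}

First let $n$ be very regular. A self-avoiding crossing that uses a marked edge must traverse its handle. A unit current sends at least $\delta$ through one of the handles in Theorem~\ref{thm:pattern}. Since $a(r)\gtrsim\delta^3a(n)$ and $V(r)\gtrsim\delta^3V(n)$, part (3) holds for $n$. It is trivial for bounded $n$.

We now show that, for very regular $n$ and all $K\ge1$,
\begin{equation}\label{eq:growth}
a(Kn)\gtrsim K^{\sigma/4}a(n).
\end{equation}
By \eqref{eq:sub}, it suffices to treat large $K$. Put $N=4Kn$ and $\gamma=\sigma/18$.

Call $z\in n\Z^3$ \emph{slow} if $m(\La_n(z),\partial\La_{2n}(z))\ge ca(n)$. For small $c$, slow sites form a finitely dependent field of density close to one. By a Peierls argument, outside an event of probability $O(K^3e^{-cK^\gamma})$, every path of diameter $K^\gamma n$ in $\La_{3N}$ crosses the annulus of a slow site.

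Let $A=\{\La_N\lr\partial\La_{2N}\}$. Its variance is bounded below, by (B2). Partition the edges into blocks of side $n$. The OSSS inequality \cite{OSSS} bounds this variance by $\sum_b\delta_b\,\mathrm{Inf}_b$. Here $\delta_b$ is the probability that an algorithm deciding $A$ reads block $b$, and $\mathrm{Inf}_b$ is the probability that resampling $b$ changes the outcome.

Exploring the clusters of a uniformly chosen intermediate sphere gives $\delta_b\lesssim K^{-\sigma}$, by (B1). Also, $\mathrm{Inf}_b$ is at most twice the probability that $A$ occurs and every crossing uses $b$. So the expected number of such pivotal blocks is $\gtrsim K^\sigma$.

On the Peierls event, every crossing passes through a slow annulus within distance $O(K^\gamma n)$ of each pivotal block. There are $O(K^{3\gamma})$ such annuli near a given block. When $p=2$, decompose the unit current into paths. A fraction $\gtrsim K^{-3\gamma}$ of it crosses one of these annuli, where it dissipates energy $\gtrsim K^{-6\gamma}a(n)^2$. When $p=\infty$, a geodesic spends length $\gtrsim a(n)$ there.

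A fraction $\gtrsim K^{-3\gamma}$ of the pivotal blocks have disjoint neighborhoods. In both cases, therefore,
\[
\E\big[m(\La_N,\partial\La_{2N})^2;A\big]\gtrsim K^{\sigma-9\gamma}a(n)^2=K^{\sigma/2}a(n)^2 .
\]
On $A$, the quantity $m(\La_N,\partial\La_{2N})$ is at most a sum of boundedly many variables $Z_{Kn}(z)$. This proves \eqref{eq:growth}.

Since $\sigma/4>2s$, it follows that each very regular scale is followed by another within a bounded ratio. The scale $1$ is very regular. Now \eqref{eq:growth} and \eqref{eq:sub} give part (1). Hence $a^*\asymp a$, and \eqref{eq:mom} gives part (2).

For part (3) at a general large scale $n$, choose a very regular $n'\le n/16$ with $n'\asymp n$. Cover the middle sphere by boundedly many cubes of radius $n'$. Every crossing must cross the annulus around one of them, so the result at scale $n'$ applies. \qed

\subsection{The gain in resistance}

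In this subsection $p=2$. We write $R_H$ for effective resistance in a graph $H$.

\begin{theorem}\label{thm:gain}
There are $c,C>0$ and events determined by $\omega\cap\La_{Cn}$, of probability $1-O(n^{-10})$, on which the following holds. Every self-avoiding open path $\gamma\subset\La_n$ of diameter at least $n/2$, with endpoints $u$ and $v$, satisfies
\[
R_{\omega\cap\La_{Cn}}(u,v)\le Cn^{-c}|\gamma|.
\]
\end{theorem}

\begin{proof}
Let $K$ be a large power of two. Put $s_j=K^j$, and let $J$ be maximal with $s_J\le n/2$. For a vertex $x$, define
\[
Y_j(x)=\sum\big\{Z_{s_j}(z): z\in s_j\Z^3,\ |z-x|\le20s_{j+1}\big\}.
\]
Call $j<J$ \emph{favorable} for $x$ if:
\begin{itemize}
\item[(F1)] the event of Theorem~\ref{thm:pattern}, centered at $x$, holds at some very regular scale in $[K^{1/2}s_j,s_{j+1}/16]$;
\item[(F2)] $Y_j(x)\le3\lambda a(s_j)$.
\end{itemize}

\emph{Most indices are favorable.} The interval in (F1) contains $c\log K$ very regular scales with disjoint annuli. Fix $\theta$ in Theorem~\ref{thm:pattern} so small that (F1) fails with probability at most $K^{-100}$ for all large $K$. This fixes $\delta$. The events (F1) are independent over $j$, so the probability of at least $J/4$ failures is at most $2^JK^{-25J}$.

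For (F2), let $Y_j'$ be the part of $Y_j$ with $|z-x|\ge10s_j$, and put $Y_0'=Y_0$. The variables $Y'_j$ with indices of a given parity are independent. By \eqref{eq:sub}, $Y_j\le Y_j'+27Y_{j-1}$. Fix $K$ so large that $a(s_j)\ge54a(s_{j-1})$ and $c_0\delta K^{1/2}\ge100$. Then
\[
\frac{Y_j}{a(s_j)}\le\sum_{i\le j}2^{i-j}\frac{Y_i'}{a(s_i)} .
\]
If (F2) fails at $j$, there is therefore $i\le j$ with $Y_i'>\lambda(4/3)^{j-i}a(s_i)$. Let $N_i$ be the number of $j\ge i$ for which this inequality holds.

By Theorem~\ref{thm:tight}(2), $\Pr[N_i\ge k]\le C_{q,K}\lambda^{-q}(3/4)^{q(k-1)}$ for $k\ge1$. Choose $q$, and then $\lambda$, so that $\E K^{200N_i}\le2$. Cauchy--Schwarz over the two parities gives $\Pr[\sum_{i<J}N_i\ge J/4]\le2^JK^{-25J}$.

A union bound now shows that, with probability $1-O(n^{-10})$, every $x\in\La_n$ has at least $J/2$ favorable indices. We work on this event.

\emph{A recursion along the path.} Divide $\gamma$ into \emph{$j$-blocks} as follows. The $0$-blocks are its edges. The $(j+1)$-blocks are unions of consecutive $j$-blocks, with diameters in $[s_{j+1}/4,s_{j+1}]$. They can be formed greedily, merging the last remainder into its predecessor.

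The \emph{$j$-cost} of a subpath of diameter at most $s_j$ is the resistance between its ends in $\omega\cap\La_{10s_j}(w)$, where $w$ is its first vertex. For a $j$-block $\beta$, let $W_j(\beta)$ be the least total $j$-cost of a subdivision of $\beta$ into subpaths.

Let $\beta$ be a $(j+1)$-block, and let $W$ be the sum of $W_j$ over its $j$-blocks. By monotonicity of resistance, $W_{j+1}(\beta)\le W$. We claim that
\begin{equation}\label{eq:contract}
W_{j+1}(\beta)\le(1-c)W\quad\text{if $j$ is favorable for some vertex $x$ of }\beta .
\end{equation}
Given this, iteration bounds the sum of $W_J$ over all $J$-blocks by $(1-c)^{J/2}|\gamma|$. Since resistance is a metric, the theorem follows.

\emph{Proof of \eqref{eq:contract}.} Taking $\beta$ as a single piece gives $W_{j+1}(\beta)\le Y_j(x)^2\le9\lambda^2a(s_j)^2$. This proves the claim if $W\ge18\lambda^2a(s_j)^2$. Otherwise, it suffices to save a constant multiple of $a(s_j)^2$.

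The block crosses the annulus in (F1), so it traverses a handle $(e,e',H)$, say from $e$ to $e'$. These edges are at distance at least $100s_j$. Let $b,b'$ be their endpoints outside $H$, and put $H^+=H\cup\{e,e'\}$.

In the subdivision realizing $W$, consider the pieces from the one containing $e$ to the one containing $e'$. Let $w$ and $w'$ be the ends of their union. Let $O$ be the graph $\omega\cap\La_{10s_{j+1}}(w)$ with $H$ deleted.

The box defining the $j$-cost of a piece contains at most one of $e,e'$, and that edge is a bridge there. So these pieces have total $j$-cost at least
\[
R_O(w,b)+R_1+R_O(b',w'),\qquad R_1:=R_{H^+}(b,b')\gtrsim a(s_j)^2 .
\]
If we merge them into a single piece, the parallel law bounds its $(j+1)$-cost by
\[
R_O(w,b)+\frac{R_1R_2}{R_1+R_2}+R_O(b',w'),\qquad R_2:=R_O(b,b').
\]

The cycle of the handle provides a path from $b$ to $b'$ in $O$. Each box $\La_{3s_j}(z)$ contains at most one of $e,e'$. Within such a box, a function admissible on $O$ thus extends admissibly to $\omega$, by a constant on $H$. Hence $R_2\le Y_j(x)^2\lesssim a(s_j)^2$. The saving is at least $R_1^2/(R_1+R_2)\gtrsim a(s_j)^2$, as required.
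\end{proof}

\section{The incipient infinite cluster}

Let $L(n)$ be $a(n)$ for $p=\infty$, and let $\rho(n)$ be $a(n)^2$ for $p=2$. Extend both to all $n$ by rounding to a power of two. Their growth bounds follow from \eqref{eq:sub} and Theorem~\ref{thm:tight}(1).

Suppose that an event $A$ depends only on edges between radii $r$ and $n$. By independence,
\[
\Pr[A,\ 0\lr\partial\La_N]\le\pi(r-1)\,\Pr[A]\,\pi(n+1,N).
\]
Dividing by $\pi(N)$ and using Theorem~\ref{thm:glz}, we obtain
\begin{equation}\label{eq:iic}
\Pr_{\mathrm{IIC}}[A]\lesssim(n/r)\Pr[A].
\end{equation}

Let $G_n$ be the cluster of $0$ in $G\cap\La_n$. Cover each dyadic annulus of radius $r\le n$ by boundedly many boxes of radius $r/16$. By \eqref{eq:iic} and Theorem~\ref{thm:tight}(1), the $m_G$-diameter of $G_n$ has expectation $\lesssim\sum_ra(r)\lesssim a(n)$. Similarly, $\Pr_{\mathrm{IIC}}[x\in G]\lesssim\pi(|x|)$, so $\E|G_n|\lesssim V(n)$.

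The lower bounds of Theorem~\ref{thm:tight}(3) also transfer by \eqref{eq:iic}. Thus the ratios
\begin{equation}\label{eq:scales}
\frac{|G_n|}{V(n)},\quad\frac{\dist_G(0,\partial\La_n)}{L(n)},\quad\frac{\max_{x\in G_n}\dist_G(0,x)}{L(n)},\quad\frac{R_G(0,\partial\La_n)}{\rho(n)},\quad\frac{\max_{x\in G_n}R_G(0,x)}{\rho(n)}
\end{equation}
are tight in $(0,\infty)$. In particular, $G$ is recurrent.

The passage from volume and resistance to the random walk is standard; compare \cite{BJKS}. We use the following form.

\begin{lemma}\label{lem:rw}
Let $A,U$ be finite sets of vertices of $G$ containing $x$. Put $r_A=1\vee\max_{y\in A}R_G(x,y)$, and let $\tau$ be the exit time from $U$. For integers $k,t\ge1$,
\begin{gather*}
\E_x\tau\le6|U|\,R_G(x,U^c),\qquad \Pr_x\big[\tau\le k|A|/12\big]\lesssim\frac{k}{R_G(x,U^c)}+\frac{r_A}{k},\\
\frac{\Pr_x[\tau>t]^2}{|U|}\lesssim p_{2t}(x,x)\lesssim\frac1{|A|}+\frac{r_A}{t}.
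\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows by summing the Green function. The lower bound on $p_{2t}$ is the Cauchy--Schwarz inequality.

An excursion from $x$ leaves $U$ with probability at most $1/R_G(x,U^c)$. Its number of visits to $y\in A$ has mean $\deg(y)/\deg(x)\ge1/6$ and second moment $O(r_A)$. By Chebyshev's inequality, $k$ excursions last longer than $k|A|/12$ except with probability $O(r_A/k)$. This gives the second bound.

It also shows that the expected number of visits to $x$ by time $2t$ is $O(r_A+t/|A|)$. Since $p_{2t}(x,x)$ is nonincreasing, the last bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Apply Theorem~\ref{thm:gain} and \eqref{eq:iic} to a shortest path from $0$ to $\partial\La_n$. Together with \eqref{eq:scales}, this gives $\rho(n)\lesssim n^{-c}L(n)$.

Use Lemma~\ref{lem:rw} with $x=0$ and $U=G_{n-1}$. Its first bound shows that $\tau_n/T(n)$ is tight from above. For the other direction, take $A=G_{\delta n}$. Since $\rho(\delta n)/\rho(n)\lesssim\delta^c$, the choice $k=\lceil\sqrt{\rho(\delta n)\rho(n)}\rceil$ makes both error terms small with high probability when $\delta$ is small. Hence $\tau_n/T(n)$ is tight in $(0,\infty)$.

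The ratio $T(Kn)/T(n)$ tends to infinity with $K$, uniformly in $n$. So for large $K$, with high probability, $\tau_{n/K}\le T(n)<\tau_{Kn}$. By \eqref{eq:scales}, this gives the claim for $\mathcal M_{T(n)}$. The claim for $p_{2T(n)}$ follows from Lemma~\ref{lem:rw} with $A=G_n$ and $U=G_{Kn}$. This proves part (1).

For part (2), fix $K$ large and $\delta>0$ small. Consider all $x\in G$ with $\delta n\le|x|\le Kn$. Take $U=G\cap\La_{\delta n/2}(x)$, and let $A$ be the cluster of $x$ in $G\cap\La_{\delta'n}(x)$. Given $\eta>0$, we can choose $\e_1,\delta',\e_2$ in this order so that, with probability at least $1-\eta$, all such $x$ satisfy
\[
R_G(x,U^c)\ge\e_1\rho(n),\qquad r_A\le\eta^2\e_1\rho(n),\qquad|A|\ge\e_2V(n).
\]
The first and third bounds follow from Theorem~\ref{thm:tight}(3), applied to finitely many annuli. The second follows from Theorem~\ref{thm:tight}(1) and (2), as in \eqref{eq:reg}. All three transfer by \eqref{eq:iic}.

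Lemma~\ref{lem:rw} with $k=\lceil\eta\e_1\rho(n)\rceil$ now gives $\e_3>0$ such that a walk from any such $x$ leaves $U$ within time $\e_3T(n)$ with probability $O(\eta)$. A walk started in $\La_{\delta n}$ must visit such an $x$ before it can move a distance $3\delta n$. So the same bound holds for a displacement of $3\delta n$ from any starting point in $G\cap\La_{Kn}$.

Part (1) gives compact containment. The strong Markov property and Aldous's criterion \cite{Ald} then give tightness. The jumps have size $1/n$, so all limits are continuous. They are unbounded because $\tau_{Kn}/T(n)$ is tight for every $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By \eqref{eq:iic} and the Borel--Cantelli lemma, the event of Theorem~\ref{thm:gain} almost surely holds for all large dyadic $n$. Given $x\in G$, let $\La_n$ be the smallest dyadic box containing a chosen geodesic from $0$ to $x$. The geodesic has diameter at least $n/2$ and length $O(n^3)$. So for all but finitely many $x$,
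\[
R_G(0,x)\le Cn^{-c}\dist_G(0,x)\lesssim\dist_G(0,x)^{1-c/3}.
\]

Finally, given $t$, choose a dyadic $n$ with $T(n)\le t\le T(2n)$. By Theorem~\ref{thm:walk} and monotonicity in $t$, both $t\,p_{2t}(0,0)/\rho(n)$ and $\mathcal M_t/L(n)$ are tight in $(0,\infty)$. Since $L(n)\lesssim n^3$, we have $\rho(n)\lesssim L(n)^{1-c/3}$. Both assertions follow for any $\e<c/3$.
\end{proof}

\end{document}
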